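\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\bm e}
\newcommand{\bw}{\bm w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{The zeroth pseudo-Landau level of a strained honeycomb lattice:\\
exponential flatness and stability under disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nonuniform strain acts on waves in a honeycomb medium like a magnetic field, and is expected to gather many states into nearly flat Landau levels. We prove this for the nearest-neighbor tight-binding model under two-dimensional strains of order one that vary on a length scale $1/\eps$, and we determine how flat the zeroth level is. The number of states of energy at most $e^{-\tau/\eps}$ is $(n(\tau)+o(1))/\eps$, where $n$ is obtained from a convex double obstacle problem. This law holds for every continuous strain profile and for bounded stationary ergodic bond disorder of any strength. Without disorder, $n(0+)$ is the unsigned pseudo-magnetic flux divided by $\pi$, so exponentially small energies account for the whole level. The level survives arbitrary bond disorder whose strength is small but independent of $\eps$, and hence far larger than the Landau gap. The results apply to triaxial, compactly supported and periodic deformations. The proof of the main theorem uses no effective Dirac equation. It shows instead that, at exponentially small energies, the characteristic polynomial of the lattice can be replaced by a monomer--dimer partition function.
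\end{abstract}

\tableofcontents

\section{Introduction}

The two bands of the honeycomb lattice meet at Dirac points, and a strain moves these points in quasi-momentum space. When the strain varies slowly, their position acts as a vector potential, whose curl is the \emph{pseudo-magnetic field}. Guinea, Katsnelson and Geim \cite{GKG} proposed using this field to create Landau levels without a magnet. Such levels have been observed in graphene \cite{Levy,Mao} and in photonic structures \cite{Barsukova,Rechtsman}. Their interest lies in the large number of states that they place in a narrow window of energies.

Li and Weinstein \cite{LW} proved that eigenstates of an effective Dirac operator produce eigenstates of the strained lattice. Their theorem concerns small strains that depend on one coordinate, and they leave triaxial and compactly supported deformations open. For a two-dimensional sample there are three basic questions. How many states does a level contain? How narrow is it? Does it survive imperfections of the lattice?

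This article answers the first question for all levels, and the other two for the zeroth level. The width of the zeroth level lies beyond every order of a multiscale expansion, and so does the reason for its stability.

\subsection{Tight-binding model with finite strain and bond disorder}

Let $\be_1=(\frac{\sqrt3}2,\frac12)$, $\be_2=(-\frac{\sqrt3}2,\frac12)$ and $\be_3=(0,-1)$ be the bond vectors, and put $\bw_\nu=\be_1-\be_\nu$. The lattice $\Lambda=\Z\bw_2+\Z\bw_3$ has cell area $c_0=3\sqrt3/2$. The cell $n\in\Lambda$ contains the nodes $A_n=n$ and $B_n=n-\be_1$. The node $A_n$ is joined to $B_{n+\bw_\nu}=A_n-\be_\nu$ with hopping coefficient $t(n,\nu)>0$. The Hamiltonian is
\begin{equation}\label{eq:H}
H=\begin{pmatrix}0&T^*\\T&0\end{pmatrix},\qquad
(T\psi)(n)=\sum_{\nu=1}^3t(n-\bw_\nu,\nu)\,\psi(n-\bw_\nu),
\end{equation}
where $T$ maps amplitudes on $A$-nodes to amplitudes on $B$-nodes. We take
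\begin{equation}\label{eq:hop}
t(n,\nu)=t_\nu(\eps n)\,\omega_\nu(n),\qquad 0<\eps\ll1 .
\end{equation}
The positive functions $t_1,t_2,t_3$ form the \emph{strain profile}, and the factors $\omega_\nu(n)$ are the \emph{bond disorder}. The lattice is \emph{clean} if $\omega\equiv1$.

If a bond of length $r$ has hopping coefficient $h(r)$, the deformation $x\mapsto x+\eps^{-1}\bm u(\eps x)$ gives
\[
t_\nu(X)=h\big(|\be_\nu+\nabla\bm u(X)\be_\nu|\big),
\]
up to errors $O(\eps)$ that affect none of the results. The strain $\nabla\bm u$ need not be small. For quadratic $\bm u$ this is the deformation of \cite{LW} with $\delta=\sqrt\eps$. The magnetic length is of order $\eps^{-1/2}$, and the Landau gap is of order $\eps^{1/2}$.

The sample consists of the cells in $\cA=\Lambda\cap\eps^{-1}\Omega$, where $\Omega\subset\R^2$ is always bounded, open and convex. We define
\begin{equation}\label{eq:N}
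N^+_\eps(E)=\#\big\{\text{singular values of }T|_{l^2(\cA)}\text{ in }[0,E]\big\},
\end{equation}
and we define $N^-_\eps(E)$ in the same way with $T^*$. These numbers have two interpretations.
\begin{enumerate}[(a)]
\item $N_\eps^+(E)+N_\eps^-(E)$ is the largest dimension of a space of states supported in the sample on which $\|H\psi\|\le E\|\psi\|$.
\item Consider the flake formed by the $A$-nodes of the sample and all their neighbors; a triangle with zigzag edges is an example. Its eigenvalues are plus and minus the singular values in \eqref{eq:N}, together with the zeros forced by its excess of $B$-nodes. Those zeros are not counted by $N_\eps^+$.
\end{enumerate}

\subsection{Summary of results}

\begin{itemize}
\item Our main result, Theorem \ref{thm:main}, is the almost sure limit
\[
\eps N^\pm_\eps(e^{-\tau/\eps})\longrightarrow-\frac{d}{d\tau}\ \inf_{0\le\phi\le\tau}\ \frac1{c_0}\int_\Omega\Gamma(X,\pm\nabla\phi)\,dX .
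\]
The convex integrand $\Gamma$ is a logarithmic moment of the density of states of a \emph{uniformly} strained lattice. The profile need only be continuous, and the disorder need not be weak.

\item In a clean lattice the pseudo-magnetic field $\beta$ has a closed form in terms of the angles of the triangle with sides $t_1,t_2,t_3$. The states of energy $O(\sqrt\eps)$ form local Landau levels with the degeneracy prescribed by $\beta$ (Proposition \ref{prop:ladder}). The zeroth level has $(\pi\eps)^{-1}\int_\Omega|\beta|$ states to leading order. All but an arbitrarily small fraction of them have exponentially small energy (Corollary \ref{cor:clean}). No analyticity is assumed.

\item The zeroth level remains exponentially flat when every bond is changed arbitrarily by a small relative amount that is \emph{independent of $\eps$} (Corollary \ref{cor:stable}). Such a perturbation mixes the two valleys and is much larger than the Landau gap.

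\item Section \ref{sec:examples} applies these results to triaxial and compactly supported deformations, and to the flat bands of periodic deformations.
\end{itemize}

\subsection{Related work}

Effective magnetic Dirac operators for strained media were derived in \cite{GRW,LW}, and wave packet dynamics was justified in \cite{BCMQ}. The linear triaxial model and the sublattice polarization of its zeroth level are studied in \cite{PAS,RGAV}. For a real magnetic field, numerical work finds an anomalously sharp zeroth level only when the bond disorder is spatially correlated \cite{KHA}. Corollary \ref{cor:stable} needs no such condition.

The closest mathematical result is due to Hitrik, Sj\"ostrand and Vogel \cite{HSV}. They count the exponentially small singular values of a weighted $\bar\partial$ operator on a Riemann surface by means of a double obstacle problem for the Laplacian, and the form of our answer was suggested by theirs. Their proof uses H\"ormander estimates and Bergman kernels for a smooth weight. These tools are not available for \eqref{eq:hop}.

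The relation between determinants and dimers is due to Kasteleyn \cite{Kas}. Motrunich, Damle and Huse \cite{MDH} related low-energy states of random hopping models to monomers. They also noted that signs obstruct this correspondence at finite disorder. Proposition \ref{prop:sign} removes the obstruction at exponentially small energies. The variational principle for dimers and the clean free energy are due to \cite{CKP,KOS}. A dual formulation in terms of gauge functions is developed for the multinomial dimer model in \cite{KW}.

Lemma \ref{lem:gauge} adapts the capacity argument of Gurvits \cite{Gur}. The proof of Proposition \ref{prop:free} uses ideas from stochastic homogenization \cite{DM} and from the blow-up method \cite{FM}. Proposition \ref{prop:ladder} is proved by the bracketing method of Colin de Verdi\`ere \cite{CdV}.

\subsection{Future directions}
\begin{enumerate}
\item For compactly supported strain we count long-lived states, but we do not construct the associated poles of the resolvent.
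\item Can strong independent disorder remove the zeroth level created by a weak triaxial strain? Theorem \ref{thm:main} reduces this to a question about flat pieces of $\Gamma$.
\item We use chiral symmetry and the positivity of the hopping coefficients in an essential way. On-site potentials and next-nearest-neighbor terms are not covered.
\end{enumerate}

\subsection{Outline of the article}

Section \ref{sec:dirac} defines the pseudo-magnetic field, and Section \ref{sec:ladder} describes the Landau levels of a clean lattice. The main theorem is stated in Section \ref{sec:main}, applied in Section \ref{sec:examples} and proved in Section \ref{sec:proof}. Appendix \ref{app:ladder} contains the proof of Proposition \ref{prop:ladder}.

\subsection{Notation and conventions}
\begin{enumerate}[(1)]
\item $L=1/\eps$ and $x_\pm=\max(\pm x,0)$. The symbol $|S|$ denotes cardinality or area.
\item Constants $C$ are independent of $\eps$, and $o(1)$ refers to $\eps\to0$.
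\item $\nabla_\nu f(n)=f(n+\bw_\nu)-f(n)$. Note that $\bw_1=0$, so $\nabla_1f=0$.
\end{enumerate}

\section{Dirac points and the pseudo-magnetic field at finite strain}\label{sec:dirac}

For $t\in(0,\infty)^3$, let $\theta_\nu(t)$ be the angle opposite to $t_\nu$ in the triangle with sides $t_1,t_2,t_3$. If one side is at least the sum of the other two, we set its angle equal to $\pi$ and the other two angles equal to $0$. The $\theta_\nu$ are then continuous, with sum $\pi$. The \emph{pseudo-magnetic field} of a continuous profile is the distribution
\begin{equation}\label{eq:beta}
\beta(X)=\frac1{c_0}\sum_{\nu=1}^3\be_\nu\cdot\nabla\big[\theta_\nu(t(X))\big].
\end{equation}

We call a profile \emph{regular} if, near $\overline\Omega$, it is $C^1$ and satisfies the strict triangle inequalities. In that case the clean symbol $\sum_\nu t_\nu(X)e^{-ik\cdot\bw_\nu}$ of $T$ vanishes exactly when its three terms close up into a triangle. Modulo the dual lattice, this happens at two distinct points $\pm K(X)$, where
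\[
K\cdot\bw_2=\theta_3-\pi,\qquad K\cdot\bw_3=\pi-\theta_2 .
\]
Since $c_0\operatorname{curl}K=\bw_2\cdot\nabla(K\cdot\bw_3)-\bw_3\cdot\nabla(K\cdot\bw_2)$, we have $\beta=\operatorname{curl}K$. To first order in the strain, this is the field $B_{\rm eff}$ of \cite{LW}.

The $k$-gradient of the symbol at $K$ is $\zeta=i(t_2e^{-i\theta_3}\bw_2+t_3e^{i\theta_2}\bw_3)\in\mathbb C^2$. The Dirac velocity $v>0$ is defined by
\begin{equation}\label{eq:v}
v^2=\operatorname{Im}(\overline{\zeta_1}\zeta_2)=2c_0\Delta,
\end{equation}
where $\Delta$ is the area of the triangle. For the undeformed lattice, $v=3/2$.

\section{Slow strain induces local Landau levels}\label{sec:ladder}

For $b\ne0$ and $\lambda>0$, put
\[
\varrho(b,v,\lambda)=\frac{|b|}\pi\,\#\big\{j\in\Z_{\ge0}:\ v^2\big((2j+1)|b|-b\big)\le\lambda^2\big\},
\qquad \varrho(0,v,\lambda)=\frac{\lambda^2}{2\pi v^2}.
\]
This counts the Landau states per unit area on one sublattice, summed over both valleys.

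\begin{proposition}\label{prop:ladder}
For a clean lattice with a regular profile,
\begin{equation}\label{eq:ladder}
\lim_{\eps\to0}\eps N^\pm_\eps(\lambda\sqrt\eps)=\int_\Omega\varrho\big(\pm\beta(X),v(X),\lambda\big)\,dX
\end{equation}
at every $\lambda>0$ at which the right side is continuous.
\end{proposition}

The proof is in Appendix \ref{app:ladder}. Since $0\le\varrho(b,v,\lambda)-b_+/\pi\le\lambda^2/(2\pi v^2)$, the right side of \eqref{eq:ladder} tends to $\pi^{-1}\int_\Omega\beta_\pm$ as $\lambda\to0$. The zeroth level therefore lies on $A$-nodes where $\beta>0$ and on $B$-nodes where $\beta<0$. However, Proposition \ref{prop:ladder} bounds its width only by $o(\sqrt\eps)$, and it gives no information once the disorder exceeds $\sqrt\eps$.

\section{Main theorem: the fine structure of the zeroth level}\label{sec:main}

We assume the following.
\begin{enumerate}[(i)]
\item The profile $t_1,t_2,t_3$ is continuous and positive on $\R^2$.
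\item The random field $(\omega_1(n),\omega_2(n),\omega_3(n))_{n\in\Lambda}$ is stationary and ergodic, with values in a compact subset of $(0,\infty)^3$.
\end{enumerate}
For a constant $t\in(0,\infty)^3$, let $T_t$ be the operator \eqref{eq:H} on the whole lattice with hopping coefficients $t_\nu\omega_\nu(n)$. Let $\delta_0$ be the unit vector at the origin, and define
\begin{equation}\label{eq:gamma}
\gamma(t)=\lim_{\lambda\downarrow0}\gamma_\lambda(t),\qquad
\gamma_\lambda(t)=\tfrac12\,\E\big\langle\delta_0,\log(T_t^*T_t+\lambda^2)\delta_0\big\rangle .
\end{equation}
Thus $\gamma(t)$ is the integral of $\log|E|$ against the density of states. We shall see that it is finite and convex in $(\log t_\nu)_\nu$. For $p\in\R^2$ and $\tau\ge0$, set
\begin{align}
\Gamma(X,p)&=\gamma\big(t_1(X)e^{p\cdot\be_1},\,t_2(X)e^{p\cdot\be_2},\,t_3(X)e^{p\cdot\be_3}\big),\notag\\
F^\pm(\tau)&=\inf\Big\{\frac1{c_0}\int_\Omega\Gamma(X,\pm\nabla\phi)\,dX:\ \phi\in C_c^\infty(\Omega),\ 0\le\phi\le\tau\Big\}.\label{eq:F}
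\end{align}
The functions $\phi$ in \eqref{eq:F} are called \emph{admissible}.

\subsection{Statement of the main theorem}

\begin{theorem}\label{thm:main}
Assume {\rm(i)} and {\rm(ii)}. The functions $F^\pm$ are finite, convex and nonincreasing. Almost surely,
\begin{equation}\label{eq:main}
\lim_{\eps\to0}\eps N_\eps^\pm\big(e^{-\tau/\eps}\big)=-\frac{dF^\pm}{d\tau}(\tau)
\end{equation}
for every $\tau>0$ at which $F^\pm$ is differentiable, and so for all but countably many $\tau$.
\end{theorem}

We write $F_{\rm cl}^\pm$ for the functions \eqref{eq:F} of the clean lattice, and $n^\pm_{\rm cl}=-dF_{\rm cl}^\pm/d\tau$.

\begin{corollary}[Exponential flatness]\label{cor:clean}
Assume {\rm(i)} and $\omega\equiv1$. Then
\begin{equation}\label{eq:mahler}
\gamma(t)=\frac1\pi\int_0^\pi\log\max\big(t_1,|t_2-t_3e^{i\alpha}|\big)\,d\alpha ,
\end{equation}
the functions $F_{\rm cl}^\pm$ are $C^1$ on $(0,\infty)$, and \eqref{eq:main} holds for every $\tau>0$. If $\beta\in L^1(\Omega)$, then
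\begin{equation}\label{eq:flux}
\lim_{\tau\downarrow0}n_{\rm cl}^\pm(\tau)=\frac1\pi\int_\Omega\beta_\pm\,dX .
\end{equation}
For a regular profile, $\eps N^\pm_\eps(E_\eps)$ converges to \eqref{eq:flux} whenever $E_\eps/\sqrt\eps\to0$ and $\eps\log E_\eps\to0$.
\end{corollary}

\begin{corollary}[Stability under disorder]\label{cor:stable}
Assume {\rm(i)} and one of the following.
\begin{enumerate}[\rm(a)]
\item The $\omega_\nu(n)$ are arbitrary numbers in a fixed interval $[\omega_{\min},\omega_{\max}]\subset(0,\infty)$, and may depend on $\eps$. Put $\eta=\log(\omega_{\max}/\omega_{\min})$.
\item The $\omega_\nu(n)$ are independent, identically distributed and satisfy {\rm(ii)}. Put $\eta=\log\E\omega-\E\log\omega$.
\end{enumerate}
Then, almost surely in case {\rm(b)}, we have for all $0<a<\tau$
\[
n_{\rm cl}^\pm(\tau+a)-\frac{\eta|\Omega|}{c_0a}
\le\liminf_{\eps\to0}\eps N^\pm_\eps(e^{-\tau/\eps})
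\le\limsup_{\eps\to0}\eps N^\pm_\eps(e^{-\tau/\eps})
\le n_{\rm cl}^\pm(\tau-a)+\frac{\eta|\Omega|}{c_0a}.
\]
\end{corollary}

Given any fraction less than one, \eqref{eq:flux} lets us choose $\tau>0$ and then $\eta>0$ so that this fraction of the zeroth level stays below $e^{-\tau/\eps}$. Neither choice depends on $\eps$ or on the arrangement of the disorder.

\paragraph{Sketch of the proof} We study $D(E)=\prod_i(s_i^2+E^2)^{1/2}$, where the $s_i$ are the singular values in \eqref{eq:N} and $E=e^{-\tau/\eps}$.

\paragraph{Step 1:} The minors of $T$ are signed sums over matchings. We show that the unmatched nodes can be moved into pairs at negligible cost, after which the signs agree. This replaces $D$ by a partition function $Z$ with positive terms.

\paragraph{Step 2:} We replace the matching constraint on a thin grid by Lagrange multipliers. Because a certain polynomial has only real zeros, this costs a bounded factor per node.

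\paragraph{Step 3:} The multipliers decouple large squares and, after rescaling, produce the function $\phi$ in \eqref{eq:F}. This gives the limit of $\eps^2\log Z$.

\paragraph{Step 4:} We identify the free energy with $\gamma$ and differentiate in $\tau$.

\section{Triaxial, compactly supported and periodic deformations}\label{sec:examples}

In this section the lattice is clean.

\paragraph{Triaxial deformation} For $\bm u=(2X_1X_2,X_1^2-X_2^2)$, the linearized hopping coefficients of \cite{LW} are
\[
t_\nu(X)=1+\tfrac b2\,\be_\nu\cdot X,\qquad b=4h'(1).
\]
Suppose that $b>0$; the opposite sign exchanges the sublattices. The profile is regular if $\overline\Omega$ lies in the triangle $\{X:\be_\nu\cdot X<1/b\text{ for all }\nu\}$. We have $\be_\nu\cdot\nabla t_\mu=\frac b4(3\delta_{\mu\nu}-1)$, and the law of cosines gives $\partial\theta_\nu/\partial t_\nu=t_\nu/(2\Delta)$. Using $\sum\theta_\nu=\pi$ and $\sum t_\nu=3$ in \eqref{eq:beta}, we find
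\[
\beta=\frac{\sqrt3\,b}{4\Delta},\qquad v^2\beta=\frac{9b}4 .
\]
The product $v^2\beta$ is constant, so \eqref{eq:ladder} is an exact staircase. For each $j\ge0$, there are $(\pi\eps)^{-1}(\int_\Omega\beta+o(1))$ singular values within $o(\sqrt\eps)$ of $\frac32\sqrt{2jb\eps}$. The cluster $j=0$ is described by Corollaries \ref{cor:clean} and \ref{cor:stable}.

For the exponential profile $t_\nu=\exp(\frac b2\be_\nu\cdot X)$ on the disc $\{|X|<\rho\}$, the range of rates is explicit:
\[
n_{\rm cl}^+(\tau)>0\quad\text{if and only if}\quad\tau<b\rho^2/4 .
\]
Indeed, $\Gamma(X,p)=\Gamma(0,p+bX/2)$. By \eqref{eq:angles} below, the convex function $\Gamma(0,\cdot)$ has its only critical point at $0$. Hence $F_{\rm cl}^+(\tau)\ge|\Omega|\Gamma(0,0)/c_0$, with equality exactly when admissible functions approximate $\frac b4(\rho^2-|X|^2)$ in $W^{1,1}(\Omega)$. This happens exactly when $\tau\ge b\rho^2/4$.

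\paragraph{Compactly supported deformations} Suppose that the profile is regular, equals $1$ outside $\Omega$, and has $\beta\not\equiv0$. For every $d<\pi^{-1}\int|\beta|$, Corollary \ref{cor:clean} provides $\tau>0$ with the following property. For small $\eps$ there is a space of dimension at least $d/\eps$, consisting of states supported in the sample, on which the evolution of the \emph{infinite} lattice satisfies
\[
\|e^{-isH}\psi-\psi\|\le|s|\,\|H\psi\|\le|s|\,e^{-\tau/\eps}\|\psi\|,\qquad s\in\R.
\]
A strained bubble therefore traps its zeroth level for an exponentially long time, although the surrounding lattice has no gap.

\paragraph{Periodic deformations} Let the profile be $\Lambda$-periodic and let $L$ be an integer. Let $I_\eps(E)$ be the number of Bloch eigenvalues of $H$ in $[-E,E]$, averaged over the Brillouin zone of the superlattice $L\Lambda$. Define $F_{\rm per}$ as in \eqref{eq:F}, with the sign $+$ and with $\Omega$ replaced by $\R^2/\Lambda$. Then
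\begin{equation}\label{eq:per}
\lim_{\eps\to0}\eps I_\eps(e^{-\tau/\eps})=-2F_{\rm per}'(\tau)\qquad\text{for all }\tau>0.
\end{equation}
For a regular profile, the right side tends to $\pi^{-1}\int_{\R^2/\Lambda}|\beta|$ as $\tau\downarrow0$.

The differentiability of $F_{\rm per}$ and the limit as $\tau\downarrow0$ are proved exactly as in Corollary \ref{cor:clean}. To obtain \eqref{eq:per}, let $\Omega$ be a parallelogram of $m\times m$ periods. Decoupling $T^*T$ along the boundaries of the translates of $\cA$ changes its Bloch matrices for the lattice $mL\Lambda$ by rank at most $CmL$. Hence
\[
\big|\tfrac12m^2I_\eps(E)-N_\eps^+(E)\big|\le CmL.
\]
Multiplying a periodic competitor by a cutoff gives $\limsup_{m\to\infty}m^{-2}F_{\rm cl}^+\le F_{\rm per}$. Extending an admissible function $m\Lambda$-periodically and averaging its $\Lambda$-translates gives $m^{-2}F_{\rm cl}^+\ge F_{\rm per}$, by convexity. So the convex functions $m^{-2}F_{\rm cl}^+$ converge to $F_{\rm per}$, and their derivatives converge as well. Letting $\eps\to0$ and then $m\to\infty$ proves \eqref{eq:per}.

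\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We treat $N_\eps^+$ and return to $N^-_\eps$ in Step 4. Fix $\tau>0$ and put $E=e^{-\tau L}$.

Let $\cB=\bigcup_\nu(\cA+\bw_\nu)$. Let $G$ be the graph with nodes $A_n$, $n\in\cA$, and $B_n$, $n\in\cB$, and with all honeycomb bonds between them. A \emph{boundary node} is a node of degree less than three in $G$; it is necessarily a $B$-node. The graph has $O(L^2)$ nodes and $O(L)$ boundary nodes, and $|\cB\setminus\cA|=O(L)$. Its hopping coefficients lie in a fixed interval $[\kappa^{-1},\kappa]$.

\subsection{Step 1: removing the signs from the determinant}

A \emph{matching} $M$ is a set of disjoint bonds of $G$, and a \emph{monomer} is a node of $G$ that it does not cover. Let $t(M)$ be the product of the hopping coefficients of $M$. Put
\[
\wt(M)=E^{|\cA|-|M|}\,t(M),\qquad Z(E)=\sum_M\wt(M).
\]
Let $T_{IJ}$ be the submatrix of $T$ with rows $I\subset\cB$ and columns $J\subset\cA$. Expansion in principal minors and the Cauchy--Binet formula give
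\begin{equation}\label{eq:CB}
D(E)^2=\prod_i(s_i^2+E^2)=\sum_{|I|=|J|}\big(E^{|\cA|-|J|}\,|\det T_{IJ}|\big)^2 .
\end{equation}

\begin{proposition}\label{prop:sign}
For arbitrary hopping coefficients in $[\kappa^{-1},\kappa]$ and all $L\ge2$,
\[
0\le\log Z(E)-\log D(E)\le CL^{5/3}\log L,\qquad C=C(\Omega,\kappa,\tau).
\]
\end{proposition}

Call a matching \emph{paired} if its monomers that are not boundary nodes can be divided into pairs, each pair having a common neighbor. This property depends only on the set of covered nodes.

\begin{lemma}\label{lem:kast}
If a paired matching covers exactly the $B$-nodes $I$ and the $A$-nodes $J$, then $|\det T_{IJ}|=\sum t(M)$, where the sum is over all matchings that cover exactly these nodes.
\end{lemma}

\begin{proof}
We first check that every honeycomb node enclosed by a cycle of $G$ is a node of $G$ of degree three. Replace each passage $A\to B\to A$ of the cycle by a straight segment. This does not change the winding number about any node off the cycle. An enclosed $A$-node therefore lies in the convex hull of $\cA$, and so belongs to $\cA$. The three neighbors of an enclosed $B$-node are enclosed or lie on the cycle, so they also belong to $\cA$.

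Two matchings with the same covered nodes differ by disjoint alternating cycles. A cycle of length $2l$ contributes $(-1)^{l-1}$ to their relative sign in the determinant. Suppose that it encloses $n_0$ nodes, $n_1$ bonds and $n_2$ hexagons. Then $n_0-n_1+n_2=1$ and $6n_2=2n_1+2l$, so $l-1\equiv n_0\pmod2$.

The enclosed covered nodes are matched with each other. The two monomers of a pair lie on a common hexagon, and hence on the same side of the cycle. Thus $n_0$ is even, and all terms of the determinant have the same sign.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $M$ have at most $k$ monomers, where $k\le C_0L$. There is a paired matching $M'$ with $|M'|\ge|M|$ and $|M\triangle M'|\le CL^{5/3}$, where $C=C(\Omega,C_0)$.
\end{lemma}

\begin{proof}
We modify $M$ repeatedly. We keep a list, initially empty, of disjoint pairs of non-boundary monomers with a common neighbor. A monomer is \emph{free} if it is neither listed nor a boundary node. The aim is to remove all free monomers.

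We use two operations. An \emph{alternating path} of length $j$ from a monomer $x$ is a simple path $x,y_1,x_1,\dots,y_j,x_j$ in $G$ with all $y_ix_i\in M$. Exchanging its matched and unmatched bonds \emph{moves} the monomer to $x_j$. Two adjacent monomers are \emph{annihilated} by adding the bond between them. If one of them was listed, its pair is deleted and its companion becomes free. At most $k$ annihilations can occur in total.

\smallskip\emph{First stage.} Suppose that there are more than $2L^{2/3}$ free monomers. More than $L^{2/3}$ of them lie on one sublattice. For each such $x$, let $X_j(x)$ be the set of endpoints of alternating paths from $x$ of length at most $j$. Put $r=\lceil C_1L^{2/3}\rceil$, with $C_1$ large. We distinguish three cases.

(a) Some $X_r(x)$ contains a boundary node. Move $x$ there.

(b) Some node of some $X_r(x)$ is adjacent to a monomer. Move $x$ to that node and annihilate the two monomers.

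(c) Neither (a) nor (b) holds. For $j<r$, every honeycomb neighbor of $X_j=X_j(x)$ then belongs to $G$ and is matched to a node of $X_{j+1}$. The set of these neighbors contains a translate of $X_j\cup(X_j+\bw_\nu)$ for $\nu=2$ and for $\nu=3$. The size of this union exceeds $|X_j|$ by at least the number of lines parallel to $\bw_\nu$ that meet $X_j$. One of these two numbers of lines is at least $|X_j|^{1/2}$. Hence
\[
|X_{j+1}|\ge|X_j|+|X_j|^{1/2}\ge\big(|X_j|^{1/2}+\tfrac13\big)^2,\qquad\text{so}\qquad|X_r|\ge r^2/9 .
\]
For large $C_1$, the number $L^{2/3}r^2/9$ exceeds the number of nodes of $G$. There are therefore alternating paths $\pi,\pi'$ of length at most $r$, from distinct free monomers $x,x'$, with a common endpoint.

Let $y$ be the first node of $\pi'$ that lies on $\pi$. It is not $x'$, because $x$ is the only monomer on $\pi$. It is not one of the $x_i'$, because its partner $y_i'$ would then lie on $\pi$ as well. So $y$ belongs to the other sublattice. Cut both paths just before $y$. The shortened paths are disjoint and end at neighbors of $y$. Move $x$ and $x'$ along them, and list the resulting pair.

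In each case $O(r)$ bonds change. Neither the number of monomers nor the number of free monomers increases, and at least one of them decreases. After at most $2k$ repetitions, which change $O(L^{5/3})$ bonds, at most $2L^{2/3}$ free monomers remain.

\smallskip\emph{Second stage.} Choose a free monomer and call it active. If it is at an $A$-node $x$, put $y=x-\be_2$. If it is at a $B$-node $x$, put $y=x+\be_1$.

If $y$ is matched, move the active monomer to the partner of $y$. Its displacement is one of $\be_1-\be_2$, $\be_3-\be_2$ and $\be_1-\be_3$. In each case its horizontal coordinate increases by at least $\sqrt3/2$. Stop if it has reached a boundary node, and otherwise repeat.

If $y$ is a monomer, annihilate $x$ and $y$. If $y$ was listed, make its companion active and repeat; the active position moves by less than $3$. Otherwise stop.

Since $G$ has diameter $O(L)$, a run with $j$ annihilations takes $O(L+j)$ steps. Every run lowers the number of free monomers. All runs together therefore change $O(L^{2/3}L+k)$ bonds and leave no free monomer.
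\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign}]
The inequality $D\le Z$ follows from \eqref{eq:CB} and the triangle inequality.

The matching that consists of all bonds with $\nu=1$ shows that $Z\ge\kappa^{-|\cA|}$. The matchings with at least $j$ uncovered $A$-nodes have total weight at most $E^j(1+3\kappa)^{|\cA|}$. Since $E=e^{-\tau L}$ and $|\cB|-|\cA|=O(L)$, at least half of $Z$ comes from matchings with at most $k=C_0L$ monomers, for a suitable $C_0$.

Apply Lemma \ref{lem:pair} to each of these, and put $q=CL^{5/3}$. Then $\wt(M)\le\kappa^q\wt(M')$, and each $M'$ arises from at most $(CL^2)^q$ matchings. There are at most $(CL^2)^k$ possible monomer sets for $M'$. By Lemma \ref{lem:kast} and \eqref{eq:CB}, the paired matchings with a given monomer set have total weight at most $D$. Hence $Z\le2\kappa^q(CL^2)^{q+k}D$.
\end{proof}

\subsection{Step 2: replacing matching constraints by multipliers}

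A \emph{configuration} is a map $\sigma:\cA\to\{0,1,2,3\}$. It selects the bond $\sigma(a)$ at the node $A_a$, or no bond if $\sigma(a)=0$. Its weight is $\wt(\sigma)=\prod_at(a,\sigma(a))$, where $t(a,0)=E$. Let $m_\sigma(n)$ be the number of selected bonds at $B_n$. Matchings are the configurations with $m_\sigma\le1$. For $S\subset\cB$ and a function $f$ on $S$, put
\begin{equation}\label{eq:ZS}
Z_S(f)=\sum_{\sigma:\ m_\sigma\le1\text{ off }S}\wt(\sigma)\exp\Big(\sum_{n\in S}\big(1-m_\sigma(n)\big)f(n)\Big).
\end{equation}

\begin{lemma}\label{lem:gauge}
For every $S\subset\cB$ there is a function $f:\cB\to[0,\log(1+3\kappa/E)]$ such that
\[
Z_S(f)\le e^{|S|}Z(E)\qquad\text{and}\qquad Z_\cB(f)\le e^{|\cB|}Z(E).
\]
\end{lemma}

\begin{proof}
We have $Z_\emptyset=Z$. Add the nodes one at a time, starting with those of $S$. It suffices to show that, given $f$ on a set $S'$ and a node $n\notin S'$, we can choose $f(n)$ in the stated interval with $Z_{S'\cup\{n\}}(f)\le eZ_{S'}(f)$.

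With $z=e^{-f(n)}$ we have
\[
Z_{S'\cup\{n\}}(f)=q(z)/z,\qquad Z_{S'}(f)=q(0)+q'(0),
\]
where $q$ is a polynomial with nonnegative coefficients and $q(0)>0$. Up to a positive factor, $q$ is obtained from
\[
\prod_{a\in\cA}\Big(E+\sum_\nu t(a,\nu)\,z_{a+\bw_\nu}\Big)
\]
as follows. For $j\notin S'\cup\{n\}$, apply $1+\partial/\partial z_j$ and set $z_j=0$. For $j\in S'$, set $z_j=e^{-f(j)}$.

The product does not vanish when all variables lie in the open upper half-plane. The operator $1+\partial/\partial z_j$ preserves this property, because the logarithmic derivative in $z_j$ is zero or has negative imaginary part. Setting a variable equal to a nonnegative number also preserves it, by Hurwitz's theorem, since the result is not identically zero. Thus $q$ has only real zeros, and
\[
q(z)=q(0)\prod_i(1+\alpha_iz)\le q(0)e^{\alpha z}\quad(z\ge0),\qquad\alpha_i>0,\quad\alpha=\frac{q'(0)}{q(0)}.
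\]
Deleting the selected bond at $B_n$ shows that $\alpha\le3\kappa/E$. The choice $z=1/(1+\alpha)$ gives $q(z)/z\le e\,(q(0)+q'(0))$.
\end{proof}

\subsection{Step 3: the variational principle for the partition function}

In this step we use linear coordinates in which $\bw_2,\bw_3$ are the standard basis. Then $\Lambda=\Z^2$, and $dX/c_0$ becomes Lebesgue measure.

\paragraph{The free energy} For a lattice rectangle $Q$, put
\[
Q^\circ=\bigcap_\nu(Q+\bw_\nu),\qquad\partial Q=\bigcup_\nu(Q+\bw_\nu)\setminus Q^\circ.
\]
Let $\cM(Q)$ be the set of maps $\sigma:Q\to\{1,2,3\}$ with $m_\sigma=1$ on $Q^\circ$. It contains the three constant maps. For $t\in(0,\infty)^3$, set
\[
Y_Q(t)=\sum_{\sigma\in\cM(Q)}\ \prod_{a\in Q}t_{\sigma(a)}\,\omega_{\sigma(a)}(a).
\]
The function $|Q|^{-1}\log Y_Q$ is convex in $(\log t_\nu)_\nu$ and $1$-Lipschitz for the maximum norm. It differs from $\max_\nu\log t_\nu$ by at most a constant. If $Q$ is partitioned into rectangles $Q_i$, restriction gives $Y_Q\le\prod_iY_{Q_i}$.

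We use the subadditive ergodic theorem \cite{AK,DM} in the following form. Let $y_Q$ be a stationary subadditive process over an ergodic system, with $|y_Q|\le C|Q|$. Then $\ell^{-2}\E y_{[0,\ell)^2}$ converges as $\ell\to\infty$. For each square $U$ and $Q=\Z^2\cap LU$, the ratio $y_Q/|Q|$ converges almost surely to the same limit as $L\to\infty$. We define
\[
g(t)=\lim_{\ell\to\infty}\ell^{-2}\,\E\log Y_{[0,\ell)^2}(t).
\]

Apply the theorem to all rational $t$ and $U$. Using the Lipschitz bound, and the inequality $\log Y_Q\ge\log Y_{Q'}-C|Q'\setminus Q|$ for $Q\subset Q'$, we obtain the following. Almost surely, for all $t$ and all $r>0$,
\begin{equation}\label{eq:erg}
\log Y_Q(t)\ge|Q|\,\big(g(t)-o(1)\big)
\end{equation}
uniformly over squares $Q$ of side at least $rL$ for which $\eps Q$ stays in a fixed bounded set.

Put $W(X,p)=g\big((t_\nu(X)e^{-p\cdot\bw_\nu})_\nu\big)$. This function is convex and uniformly Lipschitz in $p$. For $X,X'$ in a fixed large ball it satisfies
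\begin{equation}\label{eq:W}
\big|W(X,p)-\max_\nu(-p\cdot\bw_\nu)\big|\le C,\qquad|W(X,p)-W(X',p)|\le\varpi(|X-X'|),
\end{equation}
where $\varpi$ is a modulus of continuity for the functions $\log t_\nu$.

\begin{proposition}\label{prop:free}
Almost surely, for all $\tau>0$,
\[
\lim_{\eps\to0}\eps^2\log Z(e^{-\tau L})=\mathcal F(\tau):=\inf_{\phi\ \mathrm{admissible}}\int_\Omega W(X,\nabla\phi)\,dX .
\]
\end{proposition}

\begin{proof}[Proof of the upper bound]
Fix an admissible $\phi$, an integer $\ell$ and $0<\eta<1/2$. Put $\phi_\eta=\eta\tau+(1-2\eta)\phi$ and $f(n)=L\phi_\eta(\eps n)$. For a matching $\sigma$,
\[
\wt(\sigma)=\prod_{n\in\cB\setminus\cA}e^{f(n)}
\prod_{\sigma(a)\ne0}t(a,\sigma(a))\,e^{-\nabla_{\sigma(a)}f(a)}
\prod_{\sigma(a)=0}Ee^{f(a)}
\prod_{n\in\cB:\,m_\sigma(n)=0}e^{-f(n)} .
\]
The first product is at most $e^{C\eta L^2}$. Each factor in the last two products is at most $e^{-\eta\tau L}$.

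Tile $\Z^2$ by squares of side $\ell$. At each $B$-node that does not lie in $Q^\circ$ for some tile $Q\subset\cA$, discard the matching constraint and the monomer factor. This increases the sum over $\sigma$, and makes it factorize. A tile $Q\subset\cA$ with corner $n$ contributes $(1+o(1))Y_Q(\tilde t(\eps n))$, where $\tilde t_\nu=t_\nu e^{-\nabla\phi_\eta\cdot\bw_\nu}$. Each of the $O(\ell L)$ remaining $A$-nodes contributes a bounded factor. Averaging the logarithms over the $\ell^2$ positions of the tiling gives
\[
\log Z\le\ell^{-2}\sum_{n\in\cA}\log Y_{n+[0,\ell)^2}\big(\tilde t(\eps n)\big)+C\eta L^2+o(L^2).
\]
Approximate $\tilde t$ by rational constants on small rational squares, and apply the pointwise ergodic theorem. Outside a null set that is independent of $\phi$ and $\tau$,
\[
\limsup_{\eps\to0}\eps^2\log Z\le\int_\Omega\ell^{-2}\,\E\log Y_{[0,\ell)^2}(\tilde t(X))\,dX+C\eta .
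\]
Let $\ell\to\infty$ and $\eta\to0$, and minimize over $\phi$.
\end{proof}

\begin{proof}[Proof of the lower bound]
Take a sequence $\eps\to0$ that realizes the lower limit of $\eps^2\log Z$. Fix a large integer $\ell$ and a small $\rho>0$. The constants below do not depend on $\ell$, on $\rho$, or on the number $r$ chosen later.

Let $S$ consist of the boundary nodes and of all $n\in\cB$ with a coordinate divisible by $\ell$. Then $|S|\le CL^2/\ell$ for large $L$. Take $f$ from Lemma \ref{lem:gauge} and extend it by zero to $\Z^2$.

Let $\sigma:\Z^2\to\{1,2,3\}$ be any map, and compute $m_\sigma$ from its restriction to $\cA$. Since $f\ge0$,
\begin{equation}\label{eq:parts}
\sum_{n\in\cB}\big(1-m_\sigma(n)\big)f(n)
=\sum_{n\notin\cA}f(n)-\sum_{a\in\cA}\nabla_{\sigma(a)}f(a)
\ \ge\ -\sum_{n\in\Z^2}\nabla_{\sigma(n)}f(n).
\end{equation}

\smallskip\emph{Compactness.} Choose $\sigma(n)$ to minimize $\nabla_\nu f(n)$ over $\nu$, and keep only this term of $Z_\cB(f)$. Since $Z_\cB(f)\le e^{|\cB|}(1+3\kappa)^{|\cA|}$, inequality \eqref{eq:parts} gives $\sum_n\max_\nu(-\nabla_\nu f(n))\le CL^2$. We also have $\nabla_1f=0$ and $\sum_n\nabla_\nu f(n)=0$. It follows that
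\begin{equation}\label{eq:BV}
\sum_{n,\nu}|\nabla_\nu f(n)|\le CL^2 .
\end{equation}
Let $\phi_\eps$ equal $\eps f(n)$ on $\eps(n+[0,1)^2)$. These functions are bounded in $BV(\R^2)$ and supported within $O(\eps)$ of $\Omega$. They satisfy $0\le\phi_\eps\le\tau+C\eps$. Along a subsequence, they converge in $L^1$ to some $\phi\in BV(\R^2)$.

\smallskip\emph{Choice of a grid.} For $r>0$ and $j\in\Z^2$, put $U_j=rj+[-r,3r]^2$. Call $j$ \emph{good} if $U_j\subset\Omega$ and there is an affine function $\alpha_j$ with
\[
\int_{U_j}|\phi-\alpha_j|\,dX<\ell^{-2}r^3 .
\]
A $BV$ function is differentiable in the $L^1$ sense almost everywhere \cite[Section 6.1]{EG}. That is, for almost every $X$ there is an affine $\alpha$ with $\int_{|X'-X|<r}|\phi-\alpha|\,dX'=o(r^3)$ as $r\to0$. The squares $rj+[0,r)^2$ with good $j$ therefore fill $\Omega$ up to an area that tends to zero with $r$. Fix $r$ so small that this area, $\varpi(r)$ and $r/\rho^3$ are all less than $1/\ell$.

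Put $R=\ell\lfloor rL/\ell\rfloor$. For an offset $u\in\ell\Z^2\cap[0,R)^2$, consider the lattice squares $Q_j=u+Rj+[0,R)^2$. For good $j$, put $d_j(n)=f(n)-L\alpha_j(\eps n)$.

When $\eps$ is small, the rescaled cells of $Q_j\cup\partial Q_j$ lie in $U_j$ for every offset. The sum of $|d_j|$ over all cells in $U_j$ is then at most $\ell^{-2}(rL)^3$. A given point belongs to $\partial Q_j$ for at most a fraction $4\ell/R$ of the offsets. There are at most $C/r^2$ good indices, so some offset satisfies
\begin{equation}\label{eq:offset}
\sum_{j\ \rm good}\mathcal E_j\le CL^2/\ell,\qquad\text{where}\quad\mathcal E_j=\sum_{n\in\partial Q_j}|d_j(n)| .
\end{equation}
Fix such an offset. For every $j$, define the mean gradient $p_j\in\R^2$ by
\[
p_j\cdot\bw_\nu=R^{-2}\sum_{n\in Q_j}\nabla_\nu f(n).
\]

\smallskip\emph{Decoupling.} Consider the maps $\sigma:\Z^2\to\{1,2,3\}$ of the following form. On each good square, $\sigma$ is an arbitrary element of $\cM(Q_j)$. On each other square, it equals a fixed $\nu$ that minimizes $p_j\cdot\bw_\nu$.

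A node of $\cB\setminus S$ has all three neighbors in $\cA$ and in a single square $Q_j$. Thus $m_\sigma=1$ on $\cB\setminus S$. The restrictions of these maps to $\cA$ therefore occur in \eqref{eq:ZS}, with the exponent on the left of \eqref{eq:parts}. This bounds $Z_S(f)$ from below by a product over the squares. We estimate the logarithm of each factor.

If $Q_j\cup\partial Q_j$ does not meet $\cB$, the logarithm is zero and $p_j=0$. For any other square that is not good, it is at least $R^2(W(rj,p_j)-C)$, by \eqref{eq:W}. These squares contain at most $CL^2/\ell$ points in total.

Now let $j$ be good. For $\sigma\in\cM(Q_j)$, the function $m_\sigma-1_{Q_j}$ is supported in $\partial Q_j$ and bounded by $2$. Hence
\[
\Big|\sum_{a\in Q_j}\nabla_{\sigma(a)}d_j(a)\Big|\le2\mathcal E_j .
\]
For constant $\sigma$, this gives $R^2|p_j-\nabla\alpha_j|\le C\mathcal E_j$. For general $\sigma$, it allows us to replace $f$ by its affine approximation. Freeze the profile at $rj$ and apply \eqref{eq:erg}. The logarithm of the factor is at least
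\[
R^2\big(W(rj,\nabla\alpha_j)-C/\ell-o(1)\big)-2\mathcal E_j
\ \ge\ R^2\big(W(rj,p_j)-C/\ell-o(1)\big)-C\mathcal E_j .
\]

Let $p(X)=p_j$ on the rescaled square $\eps(Q_j+[0,1)^2)$, and put $V(X,p)=W(X,p)-W(X,0)$. Add the estimates, and use \eqref{eq:offset} and $\log Z\ge\log Z_S(f)-|S|$. We obtain
\begin{equation}\label{eq:lower}
\eps^2\log Z\ge\int_\Omega W(X,0)\,dX+\int_{\R^2}V(X,p(X))\,dX-C/\ell-o(1).
\end{equation}

\smallskip\emph{Smoothing.} Let $\chi_\rho$ be a nonnegative mollifier of radius $\rho$, and put $\psi=\phi_\eps*\chi_\rho$. The measure $\nabla\phi_\eps-p\,dX$ is a sum of measures of mass zero, each supported in one closed rescaled square. By \eqref{eq:BV}, the sum of their total variations is bounded. Therefore
\[
|\nabla\psi-p*\chi_\rho|\le Cr/\rho^3\le C/\ell .
\]
Jensen's inequality and \eqref{eq:W} now give
\[
\int V(X,\nabla\psi)\,dX\le\int V(X,p(X))\,dX+C\varpi(\rho)+C/\ell .
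\]

Finally, fix $X_*\in\Omega$ and put $\tilde\psi(X)=\lambda^{-1}\psi(X_*+\lambda(X-X_*))$, where $\lambda=1+C\rho$. For a suitable $C$ and small $\eps$, the convexity of $\Omega$ makes $\tilde\psi$ admissible. Since $|V(X,p)|\le C|p|$ and $\int|\nabla\psi|\le C$, replacing $\psi$ by $\tilde\psi$ changes the integral of $V$ by at most $C\rho+C\varpi(C\rho)$. Together with \eqref{eq:lower}, this yields
\[
\mathcal F(\tau)\le\liminf_{\eps\to0}\eps^2\log Z+C\big(1/\ell+\rho+\varpi(C\rho)\big).
\]
Let $\ell\to\infty$ and $\rho\to0$.
\end{proof}

\subsection{Step 4: from the free energy to the counting function}

\begin{lemma}\label{lem:ident}
We have $g=\gamma$, and consequently $\mathcal F=F^+$.
\end{lemma}

\begin{proof}
Take a constant profile $t$. By Jensen's inequality, $\phi=0$ is a minimizer in Proposition \ref{prop:free}. Proposition \ref{prop:sign} and bounded convergence then give
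\[
|\cA|^{-1}\,\E\log D(e^{-L})\to g(t).
\]

For fixed $\lambda>0$, we have $|\cA|^{-1}\E\log D(\lambda)\to\gamma_\lambda(t)$. To see this, approximate $\log(x+\lambda^2)$ uniformly by polynomials. For a polynomial, compressing $T_t^*T_t$ to $l^2(\cA)$ changes only $O(L)$ diagonal entries, each by a bounded amount. Since $D$ is increasing, it follows that $g\le\gamma$.

Conversely, let $\psi_i$ be an orthonormal eigenbasis of the compression. Jensen's inequality gives $\log(s_i^2+E^2)\ge\langle\psi_i,\log(T_t^*T_t+E^2)\psi_i\rangle$. Summing over $i$ and taking expectations gives $\E\log D(E)\ge|\cA|\gamma(t)$. Thus $g\ge\gamma$.

Since $g(\lambda t)=g(t)+\log\lambda$, we have $W(X,p)=\Gamma(X,p)-p\cdot\be_1$. The last term integrates to zero when $p=\nabla\phi$ with $\phi$ admissible.
\end{proof}

\paragraph{Completion of the proof of Theorem \ref{thm:main}}
The function $F^+$ is finite by \eqref{eq:W}, and it is nonincreasing by definition. It is convex because $\Gamma$ is convex in $p$. Put
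\[
G_\eps(\tau)=\eps^2\sum_i\log\max(s_i,e^{-\tau L}).
\]
For $0<a<\tau$, comparison term by term gives
\begin{gather}
G_\eps(\tau)\le\eps^2\log D(e^{-\tau L})\le G_\eps(\tau-a)+o(1),\label{eq:GD}\\
\frac{G_\eps(\tau)-G_\eps(\tau+a)}a\le\eps N_\eps^+(e^{-\tau L})\le\frac{G_\eps(\tau-a)-G_\eps(\tau)}a .\label{eq:GN}
\end{gather}
By Propositions \ref{prop:sign} and \ref{prop:free} and Lemma \ref{lem:ident}, the middle term of \eqref{eq:GD} tends to $F^+(\tau)$. Since $F^+$ is continuous on $(0,\infty)$, it follows that $G_\eps\to F^+$ there. Letting $\eps\to0$ and then $a\to0$ in \eqref{eq:GN} proves \eqref{eq:main} for $N^+_\eps$.

The reflection $n\mapsto-n$ turns $T^*$ into an operator of the form \eqref{eq:H} with coefficients $t(-n-\bw_\nu,\nu)$. The sample becomes $-\Omega$ and the profile becomes $t_\nu(-X)$, up to a uniform factor $1+o(1)$. This factor changes $\log Z$ by $o(L^2)$. The reflected disorder satisfies (ii). It has the same function $\gamma$, because stationarity gives $\E\langle\delta_0,(T_t^*T_t)^j\delta_0\rangle=\E\langle\delta_0,(T_tT_t^*)^j\delta_0\rangle$ for all $j$. The substitution $X\mapsto-X$ now proves \eqref{eq:main} for $N_\eps^-$.\qed

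\begin{proof}[Proof of Corollary \ref{cor:clean}]
By reflection, it suffices to treat the sign $+$. Write $F=F_{\rm cl}^+$.

By the Fourier transform, $\gamma(t)$ is the mean of $\log|t_1+t_2e^{i\alpha}+t_3e^{i\alpha'}|$ over both angles. Jensen's formula gives \eqref{eq:mahler}. By the law of cosines, the set of $\alpha\in[0,\pi]$ with $|t_2-t_3e^{i\alpha}|<t_1$ has length $\theta_1$. Using the symmetry of $\gamma$, we recover the formula of \cite{CKP}:
\begin{equation}\label{eq:angles}
t_\nu\frac{\partial\gamma}{\partial t_\nu}=\frac{\theta_\nu(t)}\pi,\qquad
\nabla_p\Gamma(X,p)=\frac1\pi\sum_\nu\theta_\nu\big((t_\mu(X)e^{p\cdot\be_\mu})_\mu\big)\,\be_\nu .
\end{equation}
In particular, $\nabla_p\Gamma$ is continuous.

For $0<a<1/2$, put $\Theta_a(X,p)=\Gamma(X,(1+a)p)+\Gamma(X,(1-a)p)-2\Gamma(X,p)$. By \eqref{eq:W}, the convex function $\lambda\mapsto\Gamma(X,\lambda p)-\lambda\max_\nu p\cdot\be_\nu$ is bounded on $[0,\infty)$, uniformly in $X\in\overline\Omega$ and $p$. Its derivative is therefore uniformly bounded on $[1/2,\infty)$, so $\Theta_a\le Ca$. For any fixed $P$, we also have $\Theta_a/a\to0$ as $a\to0$, uniformly on $\overline\Omega\times\{|p|\le P\}$.

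Since $\max_\nu p\cdot\be_\nu\ge|p|/2$, a minimizing sequence for $F(\tau)$ satisfies $|\{|\nabla\phi|>P\}|\le C/P$. Testing with $(1\pm a)\phi$ gives
\[
\limsup_{a\downarrow0}\frac{F((1+a)\tau)+F((1-a)\tau)-2F(\tau)}a\le\frac CP .
\]
As $P$ is arbitrary, the convex function $F$ is differentiable on $(0,\infty)$, and hence $C^1$.

By \eqref{eq:angles} and \eqref{eq:beta},
\[
\frac1{c_0}\int_\Omega\nabla_p\Gamma(X,0)\cdot\nabla\phi\,dX=-\frac1\pi\int_\Omega\beta\phi\,dX .
\]
Convexity of $\Gamma$ gives $0\le F(0)-F(\tau)\le\frac\tau\pi\int\beta_+$. Conversely, let $\phi\in C_c^\infty(\Omega)$ with $0\le\phi\le1$. Testing with $\tau\phi$ gives $\liminf_{\tau\downarrow0}(F(0)-F(\tau))/\tau\ge\frac1\pi\int\beta\phi$. Taking the supremum over $\phi$ proves \eqref{eq:flux}.

For the last assertion, note that $e^{-\tau/\eps}\le E_\eps\le\lambda\sqrt\eps$ for all fixed $\tau,\lambda>0$ and small $\eps$. Apply \eqref{eq:main} and \eqref{eq:ladder}, and let $\tau,\lambda\downarrow0$.
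\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Again we treat the sign $+$. We claim that, for some constant $c$ independent of $\tau$, all limit points of $\eps^2\log Z(e^{-\tau L})$ lie in the interval
\begin{equation}\label{eq:interval}
F^+_{\rm cl}(\tau)+c+[0,\eta|\Omega|/c_0].
\end{equation}
In case (a), $Z$ is increasing in every hopping coefficient. The claim follows from Proposition \ref{prop:free} applied with $\omega\equiv\omega_{\min}$ and with $\omega\equiv\omega_{\max}$. In case (b), let $Y_Q^{\rm cl}$ be the clean partition function. Two applications of Jensen's inequality give
\[
|Q|\,\E\log\omega\le\E\log Y_Q-\log Y_Q^{\rm cl}\le|Q|\log\E\omega ,
\]
and the claim again follows from Proposition \ref{prop:free}.

Proposition \ref{prop:sign} holds for arbitrary hopping coefficients. By \eqref{eq:GD}, the limit points of $G_\eps(\tau)$ therefore also lie in \eqref{eq:interval}. The result follows from \eqref{eq:GN} and the convexity of $F_{\rm cl}^+$.
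\end{proof}

\section{Summary and conclusion}

We have counted the pseudo-Landau states of a honeycomb lattice under two-dimensional strains of order one, and found the distribution of the exponentially small energies that make up the zeroth level. This distribution is governed by the obstacle problem \eqref{eq:F}, also in the presence of bond disorder. The level is stable because of positivity. At these energies the characteristic polynomial is approximated by a sum of positive terms, so small relative changes of the bonds have a small effect on the free energy, however small the Landau gap may be.

\appendix
\section{Proof of Proposition \ref{prop:ladder}}\label{app:ladder}

It suffices to treat $N^+_\eps$. The reflection of Step 4 reverses the sign of $\beta$, and its $O(\eps)$ error moves singular values by $o(\sqrt\eps)$. Put $\delta=\sqrt\eps$.

\paragraph{The model operator} Fix $X_0\in\overline\Omega$, and evaluate $\zeta$, $v$, $\beta$ and the Jacobian $DK$ there. On $L^2(\R^2_y)$, put
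\[
\Pi=-i\nabla_y-DK\,y,\qquad P_+=\zeta\cdot\Pi,\qquad P_-\Phi=\overline{P_+\overline\Phi}.
\]
Since $[\Pi_1,\Pi_2]=i\beta$, formula \eqref{eq:v} gives
\[
P_+^*P_+=\sum_{j,l}\operatorname{Re}(\overline{\zeta_j}\zeta_l)\,\Pi_j\Pi_l-v^2\beta .
\]
The coefficient matrix has determinant $v^4$. A linear change of variables of determinant one turns this operator into the Landau Hamiltonian $v^2(\Pi_1^2+\Pi_2^2-\beta)$. Its integrated density of states at $\lambda^2$ is $\frac12\varrho(\beta,v,\lambda)$.

For an open square $U$, let $\cN_U(X_0,\lambda)$ count the eigenvalues in $[0,\lambda^2]$ of the form $\sum_\pm\|P_\pm\Phi_\pm\|^2$ on $H_0^1(U)^2$. The Dirichlet counting functions per unit area of a Landau Hamiltonian on expanding parallelograms converge to its integrated density of states at all continuity points \cite{CdV,DIM}. Together with Dirichlet bracketing, this gives
\begin{equation}\label{eq:IDS}
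\frac{\cN_U(X_0,\lambda)}{|U|}\le\varrho(\beta,v,\lambda),\qquad
\liminf_{|U|\to\infty}\frac{\cN_U(X_0,\lambda)}{|U|}\ge\varrho(\beta,v,\lambda')\quad\text{for }0<\lambda'<\lambda.
\end{equation}

\begin{lemma}\label{lem:local}
Let $X_\eps\to X_0\in\overline\Omega$, and put $y(n)=\delta n-X_\eps/\delta$. Consider the form $\delta^{-2}\|T\psi\|^2$ on functions supported in $\{n:y(n)\in U\}$. For each $j$, its $j$-th eigenvalue converges to the $j$-th eigenvalue of the model form on $H_0^1(U)^2$.
\end{lemma}

\begin{proof}
Put $K_\eps=K(X_\eps)$. For $\Phi\in C_c^\infty(\R^2)$, define $J_\pm\Phi(n)=c_0^{1/2}\delta\,e^{\pm iK_\eps\cdot n}\Phi(y(n))$. Differentiating the equation for $K$ shows that the $X$-derivative of the symbol in the direction $y$ is $-\zeta\cdot DK\,y$. Taylor expansion therefore gives, in $l^2$,
\begin{equation}\label{eq:taylor}
\delta^{-1}TJ_\pm\Phi=J_\pm P_\pm\Phi+o(1),\qquad\delta^{-1}T^*J_\pm\Phi=J_\pm P_\pm^*\Phi+o(1).
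\end{equation}
Moreover, $\|J_+\Phi_++J_-\Phi_-\|^2\to\|\Phi_+\|^2+\|\Phi_-\|^2$, because $2K_\eps$ stays away from the dual lattice. The min-max principle gives the upper bound on each eigenvalue.

For the lower bound, let $\psi_\eps$ have the stated support, with $\|\psi_\eps\|=1$ and $\|T\psi_\eps\|\le C\delta$. Freezing the coefficients at $X_\eps$ changes $T\psi_\eps$ by $O(\delta)$. The frozen symbol is bounded below in modulus by a multiple of the distance to $\{\pm K_\eps\}$ on the Brillouin torus. Hence
\begin{equation}\label{eq:tight}
\int\operatorname{dist}\big(k,\{\pm K_\eps\}\big)^2\,|\widehat\psi_\eps(k)|^2\,dk\le C\delta^2 .
\end{equation}
Let $\mu_\pm^\eps$ be the measure with mass $c_0^{1/2}\delta\,e^{\mp iK_\eps\cdot n}\psi_\eps(n)$ at $y(n)$. These measures have bounded total variation and are supported in $U$. Along a subsequence they converge weakly to limits $\Phi_\pm$, and their Fourier transforms converge locally uniformly.

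We have $|\widehat\mu_\pm^\eps(\xi)|=c_0^{1/2}\delta\,|\widehat\psi_\eps(\pm K_\eps+\delta\xi)|$. Plancherel's theorem and \eqref{eq:tight} therefore show that $\Phi_\pm\in H^1(\R^2)$ and $\sum_\pm\|\Phi_\pm\|^2=1$. The limits are supported in $\overline U$, so they belong to $H_0^1(U)$. Pair $\delta^{-1}T\psi_\eps$ with $J_+\chi_++J_-\chi_-$, for test functions $\chi_\pm$, and use the second identity in \eqref{eq:taylor}. This gives
\[
\liminf\delta^{-2}\|T\psi_\eps\|^2\ge\sum_\pm\|P_\pm\Phi_\pm\|^2 .
\]
The passage to the limit is linear and preserves norms. Applying it to the span of the first $j$ eigenvectors proves the lower bound.
\end{proof}

\paragraph{Bracketing} Tile the $X$-plane by squares of side $m\delta$, and use their centers as the points $X_\eps$. Each tile has area $m^2\eps$.

For the lower bound, take $U$ of side $m-1$ and keep the tiles contained in $\Omega$. For small $\eps$, functions belonging to different tiles have disjoint supports, and so do their images under $T$. The count $N_\eps^+$ is therefore at least the sum of the local counts. Lemma \ref{lem:local} and Fatou's lemma give
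\[
\liminf_{\eps\to0}\eps N_\eps^+(\lambda\delta)\ge m^{-2}\int_\Omega\cN_U(X,\lambda')\,dX\qquad\text{for }\lambda'<\lambda .
\]

For the upper bound, take $U$ of side $m+2\sqrt m$. Choose real functions $\chi_j$, supported in the enlarged tiles, with $\sum_j\chi_j^2=1$ and $|\nabla_y\chi_j|\le Cm^{-1/2}$. Then
\[
\|T\psi\|^2-\sum_j\|T\chi_j\psi\|^2=\frac12\sum_{n,n'}(T^*T)_{nn'}\,\overline{\psi(n)}\psi(n')\sum_j\big(\chi_j(n)-\chi_j(n')\big)^2\ge-\frac{C\delta^2}m\|\psi\|^2 .
\]
So $N^+_\eps(\lambda\delta)$ is at most the sum of the local counts at $\lambda''=(\lambda^2+C/m)^{1/2}$, taken over the enlarged tiles that meet $\Omega$. For fixed $m$ these counts are uniformly bounded, since otherwise a convergent sequence of centers would contradict Lemma \ref{lem:local}. The reverse Fatou lemma gives
\[
\limsup_{\eps\to0}\eps N_\eps^+(\lambda\delta)\le m^{-2}\int_\Omega\cN_U(X,\lambda'')\,dX .
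\]
Let $m\to\infty$ in both bounds, using \eqref{eq:IDS}, and then let $\lambda'\uparrow\lambda$. This proves \eqref{eq:ladder}.\qed

\end{document}
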